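\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\RP{\mathbb{RP}}
\def\Zt{\Z_{(2)}}
\def\cS{\mathcal{S}}
\def\kh{\widehat{\kappa}}
\def\tC{\widetilde{C}}
\def\tG{\widetilde{G}}
\def\sign{\operatorname{sign}}
\def\Pin{\mathrm{Pin}(2)}
\def\co{\colon}

\title[A homomorphism from Floer K-theory]{A homology cobordism homomorphism from Seiberg--Witten Floer K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

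\begin{document}

\begin{abstract}
We show that Manolescu's invariant $\kappa$, the correction term in the $10/8$ inequality for spin four-manifolds with boundary, differs by at most three from an integer-valued homomorphism on the homology cobordism group. This homomorphism satisfies the relative $10/8$ inequality with no error term. We also show that $\kappa(Y)+\kappa(-Y)$ is always $0$, $2$ or $4$. The proofs use a quotient of $\Pin$-equivariant K-theory in whose coefficient ring $UV=0$. Over this quotient, local equivalence classes of Floer spectra are totally ordered.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Floer theory extends the constraints on intersection forms of closed smooth four-manifolds to manifolds with boundary, at the cost of a correction term. For Donaldson's theorem the correction term is Fr{\o}yshov's invariant $\delta$ \cite{Fro}, an integer-valued homomorphism on the homology cobordism group $\Theta^3_\Z$. For Furuta's $10/8$ theorem \cite{Fur} it is the invariant $\kappa$ of Manolescu \cite{ManK}; see also Furuta--Li \cite{FL} and J.~Lin \cite{Lin}.

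The invariant $\kappa$ is not additive. For instance, $\kappa(\Sigma(2,3,11))=2$ and $\kappa(-\Sigma(2,3,11))=0$. It has been computed for almost-rational plumbings and certain of their connected sums \cite{DSS}, and for certain surgeries on knots \cite{Ue}. For arbitrary homology spheres, the only results we know of on sums and orientation reversal are the one-sided inequalities
\begin{equation}\label{eq:known}
\kappa(Y_1\# Y_2)\le \kappa(Y_1)+\kappa(Y_2), \qquad \kappa(Y)+\kappa(-Y)\ge 0,
\end{equation}
which go back to \cite{ManK}. This leaves two questions open. Is $\kappa$ additive up to a bounded error? Does the $10/8$ theorem, like Donaldson's, have a correction term which is an integer-valued homomorphism?

We answer both questions affirmatively. For a compact oriented four-manifold $W$, write
\[ e(W)=b^+(W)+\tfrac18\sign(W). \]

\begin{theorem}\label{thm:main}
There is a surjective homomorphism $\kh\co\Theta^3_\Z\to\Z$ with the following properties.
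\begin{enumerate}
\item For every homology sphere $Y$, we have $\kh(Y)\le\kappa(Y)\le\kh(Y)+3$.
\item If $W$ is a smooth spin cobordism from $Y_0$ to $Y_1$, then
\[ \kh(Y_0)-\kh(Y_1)\le e(W). \]
\end{enumerate}
\end{theorem}

\noindent
Property (1) determines $\kh$, since it gives $\kh(Y)=\lim\kappa(\#^nY)/n$. We also obtain the missing halves of \eqref{eq:known}:

\begin{theorem}\label{thm:defect}
For all homology spheres $Y$, $Y_1$ and $Y_2$,
\begin{align*}
\kappa(Y)+\kappa(-Y)&\in\{0,2,4\},\\
\kappa(Y_1)+\kappa(Y_2)-\kappa(Y_1\#Y_2)&\in\{0,2,4\}.
\end{align*}
\end{theorem}

The closest earlier result concerns Manolescu's homological invariants $\alpha$, $\beta$ and $\gamma$. Stoffregen \cite{StoSums} showed that on the multiples of a fixed $Y$ they stay within a bounded distance of $\delta$. That bound must depend on $Y$, since his computations also show that $\alpha(Y)+\alpha(-Y)$ can be arbitrarily large. Our bounds are universal, and $\kh$ is independent of $\delta$.

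Our method comes from knot concordance. Dai, Hom, Stoffregen and Truong \cite{DHST}, building on work of Hom \cite{Hom}, obtain homomorphisms by reducing knot Floer complexes from $\F[U,V]$ to $\F[U,V]/(UV)$, where local equivalence classes are totally ordered. We make a similar reduction of $\Pin$-equivariant K-theory. Killing one element of the representation ring gives a multiplicative cohomology theory $A$ with coefficients
\[ \Zt[U,V]/(UV,\ U^2-2u), \qquad u \text{ a unit}. \]
The Floer spectrum of a homology sphere is, up to a formal suspension, an \emph{admissible spectrum} in the sense of Definition~\ref{def:adm}.

\begin{theorem}\label{thm:order}
The local equivalence classes over $A$ of admissible spectra form a totally ordered abelian group. This holds both for $\Pin$-spectra and for $\Z/4$-spectra.
\end{theorem}

\noindent
The order gives Theorem~\ref{thm:defect} and a real-valued homomorphism. A separate argument shows that its values are integers.

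\subsection{Properties of $\kh$}
On Seifert spaces, $\kh$ is close to the negative of the Neumann--Siebenmann invariant $\bar\mu$. We orient Seifert homology spheres as boundaries of negative definite plumbings.

\begin{proposition}\label{prop:seifert}
If $Y$ is a Seifert homology sphere, then $\kh(Y)+\bar\mu(Y)\in\{0,1\}$. Moreover,
\begin{align*}
\kh(\Sigma(2,3,12n-1))&=\kh(\Sigma(2,3,12n+5))=1,\\
\kh(\Sigma(2,3,12n+1))&=\kh(\Sigma(2,3,12n-5))=0.
\end{align*}
\end{proposition}

\begin{example}
For odd $p\ge3$, the sphere $\Sigma(p,2p-1,2p+1)$ has $\delta+\bar\mu=(p-1)/2$ \cite{StoSums}. Thus $\kh\ne\delta$ on this sphere when $p\ge5$. Both invariants equal $1$ on $\Sigma(2,3,5)$, so they are linearly independent.
\end{example}

\subsection{Topological applications of $\kh$}
For a closed spin four-manifold $Z$, the $10/8$ theorem and its refinement \cite{HLSX} bound $e(Z)$ below by a small constant. The integrality of $\kh$ allows us to round off the contributions of two pieces of $Z$ separately.

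\begin{corollary}\label{cor:round}
Let $Z=W_1\cup W_2$ be a closed smooth spin four-manifold, split along a homology sphere whose class in $\Theta^3_\Z$ is divisible by $n\ge1$. Then
\[ \lfloor e(W_1)/n\rfloor+\lfloor e(W_2)/n\rfloor\ge0. \]
In particular, if $e(W_1)<0$, then $e(W_2)\ge n$.
\end{corollary}

\begin{corollary}\label{cor:div}
Suppose that $\kappa(Y)\notin\{0,1,2,3\}$, or that $Y$ bounds a smooth spin four-manifold $W$ with $e(W)<0$. Then $Y$ has infinite order in $\Theta^3_\Z$, and its class modulo torsion is divisible by only finitely many integers.
\end{corollary}

\noindent
When $\kappa(Y)<0$ or $e(W)<0$, the assertion about the order already follows from \eqref{eq:known} or from Furuta's theorem. Related criteria coming from spin orbifolds appear in \cite{FF,Ue26}.

\begin{example}
The Milnor fiber of the singularity $(2,3,11)$ has $b^+=2$ and signature $-16$, so $e=0$. Suppose a closed connected spin manifold $Z$ contains $n$ disjoint copies of it. Applying Theorem~\ref{thm:main} to the complement of their boundary sum gives $e(Z)\ge n$. If $\sign(Z)=-16n$, this is the inequality $b^+(Z)\ge3n$ predicted by the $11/8$ conjecture. Compare the computations for connected sums in \cite{DSS}.
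\end{example}

\subsection{Remarks}
We take from \cite{DHST} the idea of passing to a quotient with $UV=0$ in order to make all objects comparable. The proof of the total order there uses bases of chain complexes, which are not available for spectra. We use a duality statement instead, Lemma~\ref{lem:duality}, which is a relative of B\"okstedt's universal coefficient theorem \cite{Bok}. The passage from subadditivity and duality to a quasimorphism is familiar from Entov--Polterovich \cite{EP}. Evaluating characters at $j\in\Pin$ follows Bryan \cite{Bry} and Manolescu \cite{ManK}. The freedom to alter the product on a quotient ring spectrum by boundary maps, which lies behind \eqref{eq:m}, is studied by Strickland \cite{Str}.

A real-valued homomorphism with property (2) alone can be extracted from Furuta's theorem using the Hahn--Banach theorem. That argument gives neither integrality nor property (1).

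\subsection*{Organization}
Section~\ref{sec:background} collects what we need about K-theory and Floer spectra. Section~\ref{sec:adm} constructs $A$ and proves Theorem~\ref{thm:order}. Section~\ref{sec:homs} defines $\kh$ and proves Theorems~\ref{thm:main} and~\ref{thm:defect}. Section~\ref{sec:appl} contains the computations and applications, and Section~\ref{sec:further} lists some questions.

We write $\F=\Z/2$, and $\Zt$ for the integers localized at $2$.

\section{Background on Floer K-theory}\label{sec:background}

\subsection{Equivariant K-theory}
Let $G=\Pin=S^1\cup jS^1\subset\HH$ and let $C=\langle j\rangle\cong\Z/4$. The letter $\Gamma$ stands for either $G$ or $C$. Let $\sigma$ be the real sign representation of $G$, with kernel $S^1$. Let $\theta$ be the standard character of $S^1$, and let $\chi$ be the character of $C$ with $\chi(j)=i$.

We work with genuine equivariant spectra \cite{LMS}. The dual of a finite spectrum $X$ is $X^\vee$, and $F(X,N)$ is the function spectrum. Let $K$ be equivariant complex K-theory, localized at $2$. It is a commutative ring spectrum \cite{Joa}, and we write $\otimes$ for the smash product of $K$-modules. For a $K$-module $N$, the reduced cohomology $N^*_\Gamma(X)$ is regarded as $\Z/2$-graded.

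Representation rings are also localized at $2$. With $w=1-[\sigma\otimes\CC]$ and $z=2-[\HH]$, we have \cite[Section 2]{ManK}
\begin{equation}\label{eq:RG}
R(G)=\Zt[w,z]/(w^2-2w,\ wz-2w)=\Zt[z]\oplus\Zt w.
\end{equation}
On $S^1$, the elements $w$ and $z$ restrict to $0$ and $2-\theta-\theta^{-1}$. On $C$, they restrict to $1-\chi^2$ and $2-\chi-\chi^{-1}$. A complex representation $E$ has an invertible Bott class $\mathbf b_E$ on $S^E$, whose restriction to $S^0$ is $\lambda_{-1}(E)$. For $E=\sigma\otimes\CC$, $\HH$ and $\chi$, this restriction is $w$, $z$ and $1-\chi$ respectively.

It follows that $N\wedge S^{\infty\sigma}\simeq N[w^{-1}]$. We have $R(G)[w^{-1}]=\Q$ and $R(C)[w^{-1}]=\Q(i)$, and in both cases localization is evaluation of characters at $j$.

Let $\Phi$ denote geometric fixed points for $C$. This functor preserves smash products, and on a suspension spectrum it takes the $C$-fixed set. Since $\Phi N=(N\wedge S^{\infty\sigma})^C$, for finite $X$ there is a natural isomorphism
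\begin{equation}\label{eq:loc}
N^*_C(X)[w^{-1}]\cong(\Phi N)^*(\Phi X),
\end{equation}
compatible with products.

\subsection{Floer spectra}
A \emph{space of type SWF at level $\ell$} is a pointed finite $G$-CW complex $I$ such that $I^{S^1}\simeq S^{\ell\sigma}$ and $G$ acts freely on the rest of $I$. Suppose $\ell$ is even and put $X=\Sigma^{-\ell\sigma}I$. The inclusion of the fixed set gives a map $S^0\to X$. Manolescu's number $k(I)$ is characterized as follows \cite[Section 3]{ManK}: the image of
\begin{equation}\label{eq:k}
K^0_G(X)\to R(G)\to R(G)[w^{-1}]=\Q
\end{equation}
is $2^{k(I)}\Zt$.

We consider pairs $(X,r)$ with $X$ as above and $r\in\Z$. Such a pair stands for the formal desuspension of $X$ by $\frac r2\HH$, so we identify it with $(\Sigma^\HH X,r+2)$. Two pairs are \emph{locally equivalent} if, after making their second entries equal in this way, there are stable $G$-maps in both directions which are equivalences on the $S^1$-fixed sets. The following is all the gauge theory used for Theorems~\ref{thm:main} and~\ref{thm:defect}.

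\begin{theorem}[\cite{ManPin,ManK}; see also \cite{StoSums}]\label{thm:swf}
Each homology sphere $Y$ has an associated pair $(X,r)$, its Floer spectrum, and the following hold.
\begin{enumerate}
\item We have $\kappa(Y)=2k(I)-r$, and $\kappa(Y)$ reduces mod $2$ to the Rokhlin invariant.
\item The local equivalence class of $(X,r)$ depends only on the class of $Y$ in $\Theta^3_\Z$. The pair of $S^3$ is $(S^0,0)$, and the pair of $Y_1\#Y_2$ is locally equivalent to $(X_1\wedge X_2,r_1+r_2)$.
\item A smooth spin cobordism $W$ from $Y_0$ to $Y_1$ with $b_1(W)=0$ gives a stable $G$-map
\[ \Sigma^{d\HH}X_0\to\Sigma^{b^+(W)\sigma}X_1,\qquad 2d=r_1-r_0-\tfrac18\sign(W). \]
On the $S^1$-fixed sets, it is induced by a linear injection between multiples of $\sigma$.
\end{enumerate}
\end{theorem}

\section{Admissible spectra and their properties}\label{sec:adm}

\subsection{A quotient of K-theory}
Define a $G$-equivariant $K$-module $A$ by the cofiber sequence
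\[ K\xrightarrow{\ 2-w\ }K\xrightarrow{\ \iota\ }A\xrightarrow{\ \partial\ }\Sigma K, \]
and put $\Lambda_\Gamma=A^*_\Gamma(S^0)$. The even part of $\Lambda_\Gamma$ is the cokernel of $2-w$ on $R(\Gamma)$, and $\partial$ identifies the odd part with the kernel. By \eqref{eq:RG}, the kernel for $G$ is $\Zt w$. Let $U$ be the odd class with $\partial U=w$, and let $V=2-z$. Then
\[ \Lambda_G=\Zt[V]/(2V)\ \oplus\ \Zt U,\qquad \Lambda_C=\Zt[i]\oplus\Zt[i]\,U, \]
where $i$ is the image of $\chi$. We have $wU=2U$ and $VU=0$.

\begin{lemma}\label{lem:product}
The element $2-w$ acts as zero on $A$, and there is a $K$-module map $A\otimes A\to A$ for which $\iota$ is a two-sided unit.
\end{lemma}

\begin{proof}
An endomorphism of $A$ whose composite with $\iota$ vanishes has the form $c\,U\circ\partial$ with $c\in\Zt$, and it sends $U$ to $2cU$. Multiplication by $2-w$ is such an endomorphism and kills $U$, so it is zero.

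Hence $\iota\otimes1\co A\to A\otimes A$ has a left inverse $p$. The endomorphism $\phi=p\circ(1\otimes\iota)$ satisfies $\phi\iota=\iota$, so $\phi=1+c\,U\partial$ for some $c$. Since $(U\partial)^2=2U\partial$ and $1+2c$ is a unit, $\phi$ is invertible. The product $p\circ(\phi^{-1}\otimes1)$ is unital on both sides.
\end{proof}

We fix such a product. We will not need it to be associative or commutative.

\begin{lemma}\label{lem:thom}
We have $U^2=2u$ for a unit $u\in\Zt$. There is an odd class $t\in A^*_G(S^\sigma)$ whose restriction to $S^0$ is a unit multiple of $U$, and multiplication by $t$ is an equivalence $A\wedge S^\sigma\simeq\Sigma A$.
\end{lemma}

\begin{proof}
Dualizing the cofiber sequence $G/S^1_+\to S^0\to S^\sigma$ gives a cofiber sequence
\[ S^0\to G/S^1_+\to S^{1-\sigma} \]
whose first map is the transfer. The transfer of $1\in R(S^1)$ is $1+[\sigma\otimes\CC]=2-w$, which vanishes in $\Lambda_G$. So there is a class in $A^0_G(S^{1-\sigma})$ whose restriction to the subgroup $S^1$ is $1\in A^0_{S^1}(S^0)=\F[\theta^{\pm1}]$. Let $t$ be its product with $\mathbf b=\mathbf b_{\sigma\otimes\CC}$.

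The external square of $t$ is $\lambda\mathbf b$ for some $\lambda\in\Zt[V]/(2V)$ which restricts to $1$ on $S^1$. As $V$ restricts to $\theta+\theta^{-1}$, it follows that $\lambda$ is a unit of $\Zt$. Write the restriction of $t$ to $S^0$ as $cU$. Then $c^2U^2=\pm\lambda w=\pm2\lambda$. On the other hand, $U^2$ is killed by $V$, so $U^2=2u$ with $u\in\Zt$. Thus $c$ and $u$ are units.

Multiplication by $t$ is an equivalence over $S^1$. Its cofiber $N$ therefore satisfies $N\wedge G/S^1_+\simeq0$, so $N\simeq N\wedge S^{\infty\sigma}\simeq N[w^{-1}]$. Now $A[w^{-1}]$ is a free $K[w^{-1}]$-module on $1$ and $U$. Multiplication by $t$ sends this basis to $cU$ and $2cu$, which is again a basis. Hence $N\simeq0$.
\end{proof}

This gives the description of $\Lambda_G$ stated in the introduction.

\subsection{Admissible spectra}
Let $\cS_C$ be the category of finite $C$-spectra. Let $\cS_G$ be the thick subcategory of $G$-spectra generated by $S^0$, $G/S^1_+$ and $G_+$. Both are closed under smash products and duals, as one checks on generators.

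\begin{definition}\label{def:adm}
A $\Gamma$-spectrum $X$ is \emph{admissible} if $X\in\cS_\Gamma$ and $\Phi X\simeq S^0$. A map $f$ between admissible spectra is \emph{local} if $\Phi f$ is an equivalence.
\end{definition}

Spaces of type SWF are admissible, including $S^\sigma$ and $S^\HH$. So are smash products, duals, and restrictions to $C$ of admissible spectra. The maps in Theorem~\ref{thm:swf} are local, as are the duality maps $S^0\to X\wedge X^\vee$ and $X^\vee\wedge X\to S^0$.

For $X\in\cS_G$, restriction induces an isomorphism
\begin{equation}\label{eq:restrict}
\Q(i)\otimes_\Q A^*_G(X)[w^{-1}]\ \cong\ A^*_C(X)[w^{-1}].
\end{equation}
Indeed, this is true for $S^0$, and both sides vanish on the other two generators.

Let $X$ be an admissible $\Gamma$-spectrum. By \eqref{eq:loc}, a class $x\in A^*_\Gamma(X)$ has a \emph{value} in
\[ A^*_C(X)[w^{-1}]\cong\Q(i)\oplus\Q(i)U, \]
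well defined up to sign. Let $v$ be the $2$-adic valuation on $\Q(i)$, normalized so that $v(1-i)=1$ and $v(2)=2$. Set $v(aU)=v(a)+1$. For a homogeneous class $x$, let $v(x)\in\Z\cup\{\infty\}$ be the valuation of its value. We use the same notation for even K-theory classes. Since $U^2=2u$, external products satisfy
\begin{equation}\label{eq:mult}
v(x\,x')=v(x)+v(x').
\end{equation}
Pulling back by a local map preserves $v$.

\begin{definition}
For an admissible $\Gamma$-spectrum $X$, let
\[ n_\Gamma(X)=\min\{v(x)\mid x\in A^*_\Gamma(X)\text{ homogeneous}\}. \]
\end{definition}

\begin{lemma}\label{lem:n}
The number $n_\Gamma(X)$ is an integer, and $n_\Gamma(S^0)=0$. Moreover:
\begin{enumerate}
\item If there is a local map $X\to X'$, then $n_\Gamma(X)\le n_\Gamma(X')$.
\item $n_\Gamma(X\wedge X')\le n_\Gamma(X)+n_\Gamma(X')$.
\item $n_\Gamma(X)+n_\Gamma(X^\vee)\ge0$.
\item Suspension by $\sigma$ raises $n_\Gamma$ by $1$, and suspension by $\HH$ raises it by $2$. Suspension by $\chi$ raises $n_C$ by $1$.
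\end{enumerate}
\end{lemma}

\begin{proof}
Some class has nonzero value, by \eqref{eq:loc} and \eqref{eq:restrict}. The valuations are bounded below because $A^*_\Gamma(X)$ is finitely generated over $\Zt[z]$, as is true for each generator of $\cS_\Gamma$. The description of $\Lambda_\Gamma$ gives $n_\Gamma(S^0)=0$.

Part (1) follows by pulling back, and (2) follows from \eqref{eq:mult}. Applying both to $S^0\to X\wedge X^\vee$ gives (3). For (4), the classes $t$ and $t\,\mathbf b_{\sigma\otimes\CC}^{-1}$ on $S^\sigma$ and $S^{-\sigma}$ have valuations $1$ and $-1$. Similarly, $v(\mathbf b_\HH^{\pm1})=\pm2$ and $v(\mathbf b_\chi^{\pm1})=\pm1$. Now use (2) in both directions.
\end{proof}

\subsection{The local equivalence group over $A$}
Write $X\le X'$ if $n_\Gamma(X\wedge X'^\vee)\le0$. By Lemma~\ref{lem:n}, applied to the duality maps, this is a preorder compatible with smash products. We say $X$ and $X'$ are \emph{locally equivalent over $A$} if $X\le X'$ and $X'\le X$. The equivalence classes form a partially ordered abelian group $\mathfrak L_\Gamma$, with inverses given by duals. Theorem~\ref{thm:order} is the first assertion of the next proposition, applied to $X\wedge X'^\vee$.

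\begin{proposition}\label{prop:total}
Let $X$ be an admissible $\Gamma$-spectrum. Then $n_\Gamma(X)\le0$ or $n_\Gamma(X^\vee)\le0$. Consequently,
\begin{equation}\label{eq:total}
0\le n_\Gamma(X)+n_\Gamma(X^\vee)\le1.
\end{equation}
\end{proposition}

To prove this, we invert $z$. We have
\[ \Lambda_G[z^{-1}]=(\Q\oplus\Q U)\times\F[V^{\pm1}],\qquad \Lambda_C[z^{-1}]=\Q(i)\oplus\Q(i)U. \]
In both cases $\Lambda_\Gamma$ embeds in its localization. The subring $\Lambda_G$ consists of the pairs $(a+a'U,f)$ with $a,a'\in\Zt$, $f\in\F[V]$ and $f(0)\equiv a \pmod 2$.

The element $w/z$ of $R(\Gamma)[z^{-1}]$ is idempotent. For any $R(\Gamma)$-module $B$, it cuts out $B[w^{-1}]$ as a direct summand of $B[z^{-1}]$. For $\Lambda_G$ this summand is the first factor, and for $\Lambda_C$ it is everything. By inspection,
\begin{equation}\label{eq:conductor}
\text{if $a\in\Lambda_\Gamma[w^{-1}]\subset\Lambda_\Gamma[z^{-1}]$ is homogeneous and $v(a)\ge1$, then $a\in\Lambda_\Gamma$.}
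\end{equation}
This is where the shape of the quotient matters. It is the analogue of the fact that in $\F[U,V]/(UV)$, a function on one axis which vanishes at the origin extends by zero over the other.

Let $\langle\ ,\ \rangle\co A^*_\Gamma(X^\vee)\times A^*_\Gamma(X)\to\Lambda_\Gamma$ be the pairing given by the product and the duality map.

\begin{lemma}\label{lem:duality}
Let $X\in\cS_\Gamma$ and $y\in A^*_\Gamma(X)[z^{-1}]$. If $\langle x,y\rangle\in\Lambda_\Gamma$ for all $x\in A^*_\Gamma(X^\vee)$, then $y$ lies in the image of $A^*_\Gamma(X)$.
\end{lemma}

\begin{proof}
We construct a duality map, check that it is an isomorphism on coefficients, and then extend over cells.

Define $\rho\co\Lambda_\Gamma[z^{-1}]\to\Q/\Zt$ by
\begin{align*}
\rho(a+a'U,f)&=(a+f_0)/2 &&\text{for }\Gamma=G,\\
\rho(a+a'U)&=\operatorname{Re}a' &&\text{for }\Gamma=C,
\end{align*}
where $f_0$ is the constant coefficient of $f$. Then $\rho$ vanishes on $\Lambda_\Gamma$. Conversely, if $\rho(x\xi)=0$ for all $x\in\Lambda_\Gamma$, then $\xi\in\Lambda_\Gamma$. For $G$, this is seen by taking $x=1$, $2$, $U$ and the positive powers of $V$. For $C$, take $x=1$, $i$, $U$ and $iU$.

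For a $\Zt[z]$-module $B$, let $B^\dagger$ be the group of homomorphisms $B\to\Q/\Zt$ which vanish on $z^nB$ for some $n$. By the Artin--Rees lemma, this functor is exact on finitely generated modules. Let $A'$ be the cofiber of $A\to A[z^{-1}]$. It is the product of $A$ with the cofiber of $K\to K[z^{-1}]$, so $A$ acts on it. For a $K$-module $P$ in the thick subcategory generated by $K\wedge\cS_\Gamma$, composition followed by $\rho$ defines
\[ D_P\co[P,A']^\Gamma_*\longrightarrow\big(\pi^\Gamma_*(A\otimes P)\big)^\dagger, \]
where the left side consists of $K$-module maps. This is a natural transformation of cohomological functors. So the modules $P$ for which it is an isomorphism form a thick subcategory $\mathcal T$.

First, $K\in\mathcal T$. Indeed, by the properties of $\rho$, the map $D_K$ embeds $z^{-n}\Lambda_\Gamma/\Lambda_\Gamma$ in the character group of $\Lambda_\Gamma/z^n\Lambda_\Gamma$. These finite groups have the same order, and we take the union over $n$.

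Next, suppose $f\co P\to P$ induces zero on the source and target of $D_P$, and that its cofiber lies in $\mathcal T$. Then $P\in\mathcal T$. To see this, note that the two long exact sequences of $f$ break into short exact sequences. The map between their middle terms is an isomorphism, so $D_{\Sigma P}$ is injective and $D_P$ is surjective.

Since $K\in\mathcal T$, we have $A\in\mathcal T$, and $A\wedge S^\sigma\in\mathcal T$ by Lemma~\ref{lem:thom}. So $A\wedge S(\sigma)_+\in\mathcal T$, where $S(\sigma)$ is the unit sphere. Taking $f=2-w$ and using Lemma~\ref{lem:product}, we get $K\wedge S(\sigma)_+\in\mathcal T$. Here $S(\sigma)$ is the orbit $G/S^1$ or $C/\{\pm1\}$.

It remains to treat the free orbit. Over $S^1$, the module $K\wedge S^1_+$ is the fiber of $K\to K\wedge S^\theta\simeq K$. Inducing up, $K\wedge G_+$ is the fiber of an endomorphism of $K\wedge G/S^1_+$, so it lies in $\mathcal T$. For $\Gamma=C$, the module $K\wedge S(\chi)_+$ is the fiber of $K\to K\wedge S^\chi\simeq K$, so it lies in $\mathcal T$. It is also the cofiber of $1-j$ on $K\wedge C_+$. Nonequivariantly, $A=K/2$ and $A'=\Sigma A$. Thus the source and target of $D_{K\wedge C_+}$ have order two, and $1-j$ acts on them as zero. Hence $K\wedge C_+\in\mathcal T$.

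We conclude that $D_{K\wedge X}$ is an isomorphism. By hypothesis it kills the image of $y$ in $A'^*_\Gamma(X)$. That image is therefore zero, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:total}]
Suppose $n_\Gamma(X^\vee)\ge1$. Choose a homogeneous element
\[ y\in A^*_\Gamma(X)[w^{-1}]\subset A^*_\Gamma(X)[z^{-1}] \]
with $v(y)=0$. One is obtained from any nonzero homogeneous element by multiplying by a rational number and, if necessary, by $U$. For each homogeneous $x\in A^*_\Gamma(X^\vee)$, the element $\langle x,y\rangle$ lies in $\Lambda_\Gamma[w^{-1}]$ and has valuation at least $1$. By \eqref{eq:conductor} it lies in $\Lambda_\Gamma$. Lemma~\ref{lem:duality} now shows that $n_\Gamma(X)\le0$.

For the upper bound in \eqref{eq:total}, suspend $X$ by a multiple of $\sigma$ so that $n_\Gamma(X^\vee)=1$. This does not change the sum, by Lemma~\ref{lem:n}(4). The lower bound is Lemma~\ref{lem:n}(3).
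\end{proof}

\section{Homomorphisms}\label{sec:homs}

\subsection{A real-valued homomorphism}
For an admissible $\Gamma$-spectrum $X$, define
\[ \nu_\Gamma(X)=\lim_{\ell\to\infty}n_\Gamma(X^{\wedge \ell})/\ell. \]
By Lemma~\ref{lem:n}(2) and (3), the limit exists, is finite, and is at most $n_\Gamma(X)$.

\begin{lemma}\label{lem:nu}
The function $\nu_\Gamma$ is an order-preserving homomorphism $\mathfrak L_\Gamma\to\mathbb R$, with $\nu_\Gamma(S^\sigma)=1$ and $\nu_\Gamma(S^\HH)=2$. It satisfies
\begin{equation}\label{eq:nun}
\nu_\Gamma(X)\le n_\Gamma(X)\le\nu_\Gamma(X)+1.
\end{equation}
If $X$ is an admissible $G$-spectrum, then $\nu_G(X)=\nu_C(X)$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:total} to $X^{\wedge \ell}$ gives $\nu_\Gamma(X^\vee)=-\nu_\Gamma(X)$. The function $\nu_\Gamma$ is subadditive, and subadditivity for duals gives the reverse inequality, so it is additive. It preserves the order because $\nu_\Gamma\le n_\Gamma$. The values on spheres come from Lemma~\ref{lem:n}(4). Next,
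\[ n_\Gamma(X)\le1-n_\Gamma(X^\vee)\le1-\nu_\Gamma(X^\vee)=1+\nu_\Gamma(X). \]
Finally, restriction of classes gives $\nu_C\le\nu_G$, and applying this to $X^\vee$ gives equality.
\end{proof}

From now on we write $\nu$ for $\nu_\Gamma$.

\subsection{Integrality}
Let $\tC$ be the unreduced suspension of $C$, that is, the cofiber of $C_+\to S^0$. It is an admissible $C$-spectrum. Its smash square is the unreduced suspension of the join $C*C$. Both $C*C$ and $S(\chi)$ are connected free $C$-complexes of dimension one, so there are $C$-maps between them in both directions. This gives local maps
\begin{equation}\label{eq:half}
\tC\wedge\tC\to S^\chi\quad\text{and}\quad S^\chi\to\tC\wedge\tC,
\end{equation}
and hence $\nu(\tC)=\frac12$. Thus integrality fails for $C$-spectra, and a proof for $G$-spectra must use the circle. We will establish the following formula.

\begin{theorem}\label{thm:integer}
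For every admissible $G$-spectrum $X$,
\[ \nu(X)=n_C(\tC\wedge X)-1. \]
In particular, $\nu(X)$ is an integer.
\end{theorem}

The main step is to show that the right side is subadditive. The ordinary product misses this by one. We will correct it so that the result becomes divisible by the Euler class of $\sigma$.

Let $Q=G_+\wedge_C\tC$. This is the mapping cone of $G\to G/C$, based at the cone point. Put $M=F(Q,K)$. For a $G$-spectrum $X$, we have
\begin{equation}\label{eq:adjoint}
[X,A\otimes M]^G_*=A^*_G(Q\wedge X)=A^*_C(\tC\wedge X).
\end{equation}
The group $K^0_G(Q)$ is the augmentation ideal of $R(C)$. Let $\varpi\co K\to M$ be its element $1-\chi$.

Let $T=j\CC\subset\HH$, on which $G$ acts by conjugation. Its unit circle is $S(T)=G/C$, and its restriction to $C$ is $1+\sigma$. The cofiber sequence $S(T)_+\to S^0\to S^T$ has a connecting map $S^{T-1}\to G/C_+$. Composing with the inclusion in $Q$ gives
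\[ \tau\co S^{T-1}\to Q. \]
Nonequivariantly, $\tau$ represents the homology class of the circle $G/C\subset Q$. The Bott class of $T\otimes\CC$ gives an equivalence $\vartheta\co K\to F(S^{2T-2},K)$. As a class on $S^{2T-2}$, it has $v(\vartheta)=v(w)=2$.

Identify $M\otimes M$ with $F(Q\wedge Q,K)$, and let $\Delta\co Q\to Q\wedge Q$ be the diagonal. The corrected product is
\begin{equation}\label{eq:m}
m=\Delta^*+\varpi\circ\vartheta^{-1}\circ(\tau\wedge\tau)^*\co M\otimes M\to M.
\end{equation}

\begin{lemma}\label{lem:null}
The map $\iota\otimes m\co M\otimes M\to A\otimes M$ is null as a map of $S^1$-equivariant $K$-modules.
\end{lemma}

\begin{proof}
We first reduce to a nonequivariant statement. As an $S^1$-space, $G$ is two copies of $S(\theta)$, and each maps to $G/C=S(\theta^2)$ by squaring. Let $Q_0\subset Q$ be the mapping cone on the first copy. Then stably
\[ Q\simeq Q_0\vee\Sigma S^1_+ \]
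over $S^1$. There is a cofiber sequence $Q_0\to S^\theta\to S^{\theta^2}$. Comparing restrictions to $S^0$ shows that its second map pulls $\mathbf b_{\theta^2}$ back to $(1+\theta)\mathbf b_\theta$. Therefore
\begin{equation}\label{eq:Q0}
F(Q_0,K)\simeq K/(1+\theta).
\end{equation}
Over $S^1$ we have $w=0$, so $2$ acts as zero on $A$ by Lemma~\ref{lem:product}. Hence
\[ F(Q_0,A)\simeq A/(1+\theta)\simeq A/(1-\theta)\simeq F(S^1_+,A). \]
It follows that, over $S^1$, the module $A\otimes M$ is coinduced from the trivial group. By adjunction, a map into it is null if its underlying nonequivariant map is null.

Now forget all group actions. The space $Q$ is a connected two-dimensional complex. So there is a map $g\co Q\to S^2$ with $g^*\vartheta=\varpi$, and $m$ is induced by the stable map
\[ h=\Delta+(\tau\wedge\tau)\circ g\co Q\to Q\wedge Q. \]
Since $2\iota=0$, it suffices to show that $h$ is divisible by $2$. As $Q\wedge Q$ is simply connected, the group of such stable maps is $H^2(Q;H_2(Q\wedge Q;\Z))$. Top-degree cohomology is right exact in the coefficients. Thus $h$ is divisible by $2$ if and only if it vanishes on $H^2(Q\wedge Q;\F)$. That is, we must check that
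\begin{equation}\label{eq:cup}
a\smile a'=a(\tau)\,a'(\tau)\,c_1(\varpi)\in H^2(Q;\F)\qquad\text{for all }a,a'\in H^1(Q;\F).
\end{equation}

The space $Q$ is the union of the two projective planes $Q_0$ and $jQ_0$, whose fundamental classes span $H_2(Q;\F)$. In each of them the circle $G/C$ is an $\RP^1$. So $a\smile a'$ takes the value $a(\tau)a'(\tau)$ on each.

The group $K^0_{S^1}(Q_0)$ is the augmentation ideal of $R(\{\pm1\})$, which is generated by the restriction of $\varpi=1-\chi$. By \eqref{eq:Q0}, this group surjects onto the nonequivariant group $\widetilde K^0(Q_0)=\Z/2$. Hence $c_1(\varpi)$ is odd on $Q_0$. Since $\varpi$ is $G$-equivariant, the same is true on $jQ_0$. This proves \eqref{eq:cup}.
\end{proof}

Let $X$ and $X'$ be admissible $G$-spectra. By \eqref{eq:adjoint}, the map $m$ and the product on $A$ define a pairing
\[ A^*_C(\tC\wedge X)\times A^*_C(\tC\wedge X')\to A^*_C(\tC\wedge X\wedge X'),\qquad (x,x')\mapsto x*x'. \]

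\begin{lemma}\label{lem:star}
If $x$ and $x'$ are homogeneous and have nonzero values, then $v(x*x')=v(x)+v(x')$.
\end{lemma}

\begin{proof}
The term $\Delta^*$ in \eqref{eq:m} gives the external product, pulled back along the diagonal of $\tC$. This diagonal is local, so the term has valuation $v(x)+v(x')$. The other term has valuation
\[ v(\varpi)-v(\vartheta)+v(\tau^*x)+v(\tau^*x')=v(\tau^*x)+v(\tau^*x')-1. \]
Here $\tau^*x$ is a class on $S^{T-1}\wedge X$, which is admissible as a $C$-spectrum. It therefore suffices to show that $v(\tau^*x)\ge v(x)+1$, since the second term then has strictly greater valuation than the first.

Invert $w$, and let $L=G\times_C\chi$, a line bundle over $G/C$. By \eqref{eq:restrict}, the restriction of $x$ to $G/C_+\wedge X$ is an external product $(a+a'L)\,y$, where $a,a'\in\Q$ and $y\in A^*_G(X)[w^{-1}]$ is homogeneous. Thus $v(x)=v(a+a'i)+v(y)$.

The circle $G/C$ has two $C$-fixed points, and $j$ acts on the fibers of $L$ over them by $i$ and $-i$. On geometric fixed points, the connecting map $S^{T-1}\to S(T)_+$ is the difference of these two points. So $\tau^*(a+a'L)$ has value $\pm2a'i$, and
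\[ v(\tau^*x)=v(a')+2+v(y). \]
Finally, write $a+a'i=(a+a')-a'(1-i)$. Nonzero rational numbers have even valuation, so the two summands have different valuations. Hence $v(a+a'i)\le v(a')+1$, which gives the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
Write $f(X)=n_C(\tC\wedge X)-1$. Smash $A\otimes M$ with the cofiber sequence
\[ S^{-\sigma}\to S^0\to F(G/S^1_+,S^0). \]
By Lemma~\ref{lem:null}, the map $\iota\otimes m$ lifts to a $G$-equivariant $K$-module map
\[ M\otimes M\to(A\otimes M)\wedge S^{-\sigma}. \]
Tensor this lift with $A$ and multiply the two copies of $A$. Since the product is unital, the result is a lift of $1\otimes m\co A\otimes M\otimes M\to A\otimes M$.

Consequently, every class $x*x'$ is the restriction of a class on $\tC\wedge X\wedge X'\wedge S^\sigma$. The inclusion $S^0\to S^\sigma$ is local, so the two classes have the same valuation. Choose $x$ and $x'$ of least valuation. Lemmas~\ref{lem:star} and~\ref{lem:n}(4) give
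\[ n_C(\tC\wedge X\wedge X')+1\le n_C(\tC\wedge X)+n_C(\tC\wedge X'). \]
That is, $f(X\wedge X')\le f(X)+f(X')$. Together with \eqref{eq:nun}, this yields
\[ \nu(\tC)+\ell\,\nu(X)-1\le f(X^{\wedge\ell})\le\ell f(X) \]
for all $\ell\ge1$. Hence $\nu(X)\le f(X)$ for every admissible $G$-spectrum $X$.

The first map in \eqref{eq:half} is adjoint to a local map $\tC\to\tC^\vee\wedge S^\chi$. Using Lemma~\ref{lem:n} and then \eqref{eq:total} for the group $C$, we obtain
\[ n_C(\tC\wedge X^\vee)\le n_C\big((\tC\wedge X)^\vee\big)+1\le2-n_C(\tC\wedge X). \]
This says that $f(X)\le-f(X^\vee)$. Therefore
\[ \nu(X)\le f(X)\le-f(X^\vee)\le-\nu(X^\vee)=\nu(X).\qedhere \]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:defect}}
We first compare $A$ with K-theory.

\begin{lemma}\label{lem:kappa}
If $Y$ has Floer spectrum $(X,r)$, then
\[ n_G(X)-r\le\kappa(Y)\le n_G(X)-r+2. \]
\end{lemma}

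\begin{proof}
By \eqref{eq:k} and Theorem~\ref{thm:swf}(1), the number $\kappa(Y)+r$ is the least valuation of a class in $K^0_G(X)$. The map $\iota$ preserves valuations, which gives the first inequality.

For the second, take a homogeneous $x\in A^*_G(X)$ of least valuation. If $x$ is even, replace it by $Ux$. Then $x$ is odd and $v(x)\le n_G(X)+1$. Since $\partial U=w$ has value $2$, the class $\partial x\in K^0_G(X)$ has valuation $v(x)+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Y$ has Floer spectrum $(X,r)$, define
\[ \kh(Y)=\nu(X)-r. \]
This is compatible with the identification of pairs because $\nu(S^\HH)=2$. By Theorem~\ref{thm:swf}(2) and Lemma~\ref{lem:nu}, it is a homomorphism on $\Theta^3_\Z$. Its values are integers by Theorem~\ref{thm:integer}. Property (1) follows from Lemma~\ref{lem:kappa} and \eqref{eq:nun}.

For (2), we may assume $b_1(W)=0$ after spin surgeries on loops, which do not change $e(W)$. The local map in Theorem~\ref{thm:swf}(3) gives
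\[ \nu(X_0)+r_1-r_0-\tfrac18\sign(W)\le\nu(X_1)+b^+(W), \]
which is the required inequality.

Property (1), applied to $Y$ and $-Y$, gives
\begin{equation}\label{eq:squeeze}
-\kappa(-Y)\le\kh(Y)\le\kappa(Y).
\end{equation}
Since $\kappa(\pm\Sigma(2,3,5))=\pm1$ \cite[Theorem 1.2]{ManK}, we have $\kh(\Sigma(2,3,5))=1$, and $\kh$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Let $(X,r)$ and $(X',r')$ be the Floer spectra of $Y$ and $-Y$. By Theorem~\ref{thm:swf}(2), there is a local map $X\wedge X'\to S^{d\HH}$ with $2d=r+r'$. Its adjoint $X'\to X^\vee\wedge S^{d\HH}$ is local, so $n_G(X')\le n_G(X^\vee)+r+r'$. Lemma~\ref{lem:kappa} and \eqref{eq:total} give
\[ \kappa(Y)+\kappa(-Y)\le n_G(X)+n_G(X^\vee)+4\le5. \]
The left side is even by Theorem~\ref{thm:swf}(1), and it is nonnegative by \eqref{eq:squeeze}. This proves the first statement.

The external product in K-theory and Theorem~\ref{thm:swf}(2) show that $\kappa$ is subadditive. Hence
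\[ \kappa(Y_1)\le\kappa(Y_1\#Y_2)+\kappa(-Y_2)\le\kappa(Y_1\#Y_2)+4-\kappa(Y_2). \]
So $\kappa(Y_1)+\kappa(Y_2)-\kappa(Y_1\#Y_2)$ lies between $0$ and $4$. It is even because the Rokhlin invariant is additive.
\end{proof}

\section{Seifert spaces and spin fillings}\label{sec:appl}

\subsection{Seifert spaces}
We use two results of Stoffregen \cite{StoSeifert}. The first is that $\beta(Y)=-\bar\mu(Y)$ for a Seifert homology sphere $Y$. The second is that its Floer spectrum has a \emph{$j$-split} representative $(X,r)$. This means that $I/I^{S^1}$ is a wedge of two $S^1$-spaces exchanged by $j$, so the cofiber of $S^0\to X$ is induced from $S^1$.

Recall that $H^*(BG;\F)=\F[\mathsf q,\mathsf v]/(\mathsf q^3)$, with $\mathsf q$ and $\mathsf v$ in degrees $1$ and $4$. Let $d$ be the least degree congruent to $1$ mod $4$ in which $\widetilde H^*_G(X;\F)$ has a class not killed by any power of $\mathsf v$. By definition, $\beta(Y)=\frac12(d-1)-r$.

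\begin{proof}[Proof of Proposition~\ref{prop:seifert}]
Take a $j$-split representative. The inclusion $S^0\to S^\sigma$ is null over $S^1$, so the obstruction to extending it over $X$ vanishes. We obtain local maps
\[ S^0\to X\to S^\sigma. \]
Hence $0\le\nu(X)\le1$, and Theorem~\ref{thm:integer} gives $\nu(X)\in\{0,1\}$.

The Thom class of $\sigma$ pulls back to a class of degree $1$ on $X$ which restricts to $\mathsf q$ on $S^0$. By the localization theorem, all classes of negative degree on $X$ are $\mathsf v$-torsion. So $d=1$ and $r=-\beta(Y)=\bar\mu(Y)$. Thus $\kh(Y)+\bar\mu(Y)=\nu(X)\in\{0,1\}$.

By \cite[Theorem 1.2]{ManK}, we have $\kappa(\pm\Sigma(2,3,12n+1))=0$ and $\kappa(\pm\Sigma(2,3,12n+5))=\pm1$. These two cases therefore follow from \eqref{eq:squeeze}.

Let $\tG$ be the unreduced suspension of $G$. By \cite[Section 5]{ManK}, the Floer spectra of $\Sigma(2,3,12n-1)$ and $\Sigma(2,3,12n-5)$ are $(\tG,0)$ and $(\tG,1)$, up to wedge summands made of free cells. Such summands do not affect $\nu$. The map $G\to G/S^1$ gives a local map $\tG\to S^\sigma$, so $\nu(\tG)\le1$. The inclusion $C\subset G$ gives a local $C$-map $\tC\to\tG$, so $n_C(\tC\wedge\tG^\vee)\le0$. By Theorem~\ref{thm:integer}, $\nu(\tG^\vee)\le-1$. Hence $\nu(\tG)=1$, which gives the remaining values.
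\end{proof}

\subsection{Spin fillings}

\begin{proof}[Proof of Corollary~\ref{cor:round}]
Write $[\partial W_1]=n[Y]$. Remove a ball from each $W_i$. Theorem~\ref{thm:main}(2) then gives $e(W_1)\ge-n\kh(Y)$ and $e(W_2)\ge n\kh(Y)$. Since $\kh(Y)$ is an integer,
\[ \lfloor e(W_1)/n\rfloor\ge-\kh(Y)\quad\text{and}\quad\lfloor e(W_2)/n\rfloor\ge\kh(Y). \]
Adding these proves the corollary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
In either case, Theorem~\ref{thm:main} shows that $\kh(Y)\ne0$, so $Y$ has infinite order. If $[Y]$ is divisible by $n$ modulo torsion, then $n$ divides $\kh(Y)$.
\end{proof}

\section{Further remarks}\label{sec:further}

\subsection{Sharpness}
The inequality in Theorem~\ref{thm:main}(2) cannot be made strict, even when $b^+>0$. Indeed, $-\Sigma(2,3,11)$ has $\kh=-1$, and it bounds the nucleus of the K3 surface, which has $b^+=1$ and signature zero.

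We do not know whether the constants in Theorem~\ref{thm:main}(1) and Theorem~\ref{thm:defect} are optimal.

\begin{question}
Is there a homology sphere with $\kappa(Y)+\kappa(-Y)=4$? Is there one with $\kappa(Y)=\kh(Y)+3$?
\end{question}

\subsection{Structure of $\mathfrak L_G$}
In \cite{DHST}, the total order leads to a list of standard representatives, and from these to infinitely many homomorphisms. We have extracted only one homomorphism from $\mathfrak L_G$, the one which measures an element against the multiples of $S^\sigma$.

\begin{question}
Do the elements of $\mathfrak L_G$ have standard representatives? If so, which of the resulting invariants constrain spin cobordisms?
\end{question}

\end{document}
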